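# The Breuil–Mézard identities for tame $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasi-split reductive group over a $p$-adic field which splits over a tame extension and has a twisting element. We realize the special fibres of its potentially crystalline stacks as traces of correspondences between moduli of prismatic crystals, and we study these traces in a twisted loop group. We obtain:

- the Breuil–Mézard identities for $G$ in the Chow group of the Emerton–Gee stack, for all primes, all regular Hodge types and all tame inertial types;
- the same identities between cycles, and between multiplicities of deformation rings, when $p$ is good;
- an application to crystalline lifts for ramified groups.

**Contents.** 1. Introduction. 2. Crystals with tame descent data. 3. Correspondences and their traces. 4. Potentially crystalline cycles as traces. 5. Twisted traces and Brauer characters. 6. From cycle classes to cycles.

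## 1. Introduction

This paper proves the identities predicted by Lin's extension [Lin, Conjecture 2] of the geometric Breuil–Mézard conjecture to ramified groups. We put no bound on the Hodge type and no genericity condition on the inertial type. The conjecture also predicts that the cycles involved are effective, and we do not prove this.

Let $F/\mathbb Q_p$ be any finite extension, with residue field $k$. Let $G$ be a pinned quasi-split group over $F$ which splits over a tame extension of $F$. Put $\mathbf G=\operatorname{Res}_{F/\mathbb Q_p}G$, and let $d$ be the number of its positive absolute roots. We fix a weight $\eta$ of $\mathbf G$ which pairs to $1$ with every simple coroot. Such a twisting element exists if $G^{\rm der}$ is simply connected.

Let $\underline G$ be the reductive quotient of the superspecial parahoric, restricted from $k$ to $\mathbb F_p$. A *parahoric Serre weight* is an irreducible $\bar{\mathbb F}_p$-representation of $\underline G(\mathbb F_p)$.

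### 1.1. Motivation

The Breuil–Mézard conjecture says that congruences between locally algebraic types are reflected in the special fibres of Galois deformation rings. For $\mathrm{GL}_2(\mathbb Q_p)$ the main cases are due to Kisin and Paškūnas [Ki09, Pa15]. In higher rank there are results:

- for inertial types that are generic relative to the Hodge type, for $\mathrm{GL}_n$ [LLHLM] and for unramified groups [FLH];
- for crystalline representations of small weight in split groups [Ba, PY];
- in some three-dimensional cases [BLL].

We know of no earlier case for a ramified group, apart from tori and Weil restrictions of unramified groups.

For ramified groups, the algebraic factor of a type is governed by the absolute root system and the smooth factor by the root system of $\underline G$. For a ramified unitary group in $2n$ variables, one has to restrict representations of $\mathrm{GL}_{2n}$ to $\mathrm{Sp}_{2n}(k)$. The problem is to find this branching on the Galois side.

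### 1.2. The identities

Let $\mathcal X$ be the Emerton–Gee stack of ${}^LG$ [Lin-a]. Its reduced substack $\mathcal X_{\rm red}$, which we view over $\bar{\mathbb F}_p$, is of finite type. The framed deformation rings $R_{\bar\rho}$ are versal rings of $\mathcal X$.

For a regular dominant weight $\lambda$ of $\mathbf G$ and a tame inertial type $\tau$, let $R^{\lambda,\tau}_{\bar\rho}$ be the potentially crystalline quotient of $R_{\bar\rho}$. Let $Z(\lambda,\tau)$ be the cycle of the special fibre of the potentially crystalline stack. It is the $d$-cycle on $\mathcal X_{\rm red}$ whose pullback to each $\operatorname{Spec}R_{\bar\rho}$ is the cycle of the special fibre of $R_{\bar\rho}^{\lambda,\tau}$.

In 2.1.2 we attach to $\tau$ a Brauer character $\bar\sigma(\tau)$ of $\underline G(\mathbb F_p)$, with rational coefficients. For generic $\tau$ it is the Deligne–Lusztig character $\bar V(\mathrm{DL}^{-1}(\tau))$ of [Lin]. In general that expression is multi-valued, and $\bar\sigma(\tau)$ is a signed average of its values.

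**Theorem 1** (Theorem 5.2.1). *For every prime $p$ there are classes $Z_\sigma\in \mathrm{CH}_d(\mathcal X_{\rm red})_{\mathbb Q}$, indexed by parahoric Serre weights, such that*
$$Z(\lambda,\tau)=\sum_\sigma\big[\bar\sigma(\tau)\otimes\overline{V(\lambda-\eta)}:\sigma\big]\,Z_\sigma$$
*for all regular dominant $\lambda$ and all tame $\tau$. If $G$ and $\underline G$ have simply connected derived groups, the $Z_\sigma$ are unique and are classes of integral cycles.*

**Theorem 2** (Theorem 6.2.1). *If $p$ is good for $G$, then $\dim\mathcal X_{\rm red}\le d$. Hence Theorem 1 is an equality of cycles. It then gives the corresponding equalities of cycles and of Hilbert–Samuel multiplicities for the special fibres of all the rings $R_{\bar\rho}^{\lambda,\tau}$.*

Every prime is good in type $A$, every odd prime is good in types $B,C,D$, and every $p\ge7$ is good in all types. Dimension results for classical groups, for $F_4$, and for fields of large degree are in [EG, Lin-b, Lin-c].

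### 1.3. Crystalline lifts for ramified groups

Let $\tau_0$ be the type $g\mapsto1\rtimes g$. Question C of [Lin] proposes that, for a ramified group, "crystalline" should mean potentially crystalline of type $\tau_0$. We have $\bar\sigma(\tau_0)=1$, so Theorem 1 relates these lifts to Serre weights exactly as for split groups.

**Theorem 3** (Corollary 6.3.1). *Let $p$ be good. Suppose $\bar\rho$ has a potentially crystalline lift of regular Hodge type and tame inertial type. Then it has one of type $(\lambda,\tau_0)$ for every $\lambda$ which is far enough from the walls and lies in a suitable coset of a finite index subgroup of the weight lattice.*

### 1.4. The method

Crystals on the logarithmic prismatic site which are trivial at the origin of the Breuil–Kisin disc form a pro-smooth stack. Potentially crystalline parameters are the fixed points of a contracting correspondence on this stack, and $Z(\lambda,\tau)$ is the trace of that correspondence. Equivariant localization turns correspondences into elements of a group algebra. The cyclic property of the trace then gives relations between the $Z(\lambda,\tau)$.

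To obtain all the relations between Brauer characters, we also need correspondences which realize the Demazure operators of $\underline G$. We construct them in characteristic $p$, from paths in the apartment along which a Moy–Prasad depth decreases (Proposition 3.4.3). This is the step which connects the two root systems.

Several ideas come from earlier work.

- Degenerations of flag varieties and their localization were applied to this conjecture in [Ba, FLH, PY].
- The convolution formalism and the wall-crossing generators are nonlinear versions of those for Coulomb branches [BFN, We].
- The Weyl group action is modelled on Lusztig's affine Springer action, which is also central to [FLH].
- Proposition 2.3.2 is a relative of the theorem of Bhatt and Lurie that Frobenius contracts the Hodge–Tate divisor [BL, §3.6].

### 1.5. Future directions

**Question A.** Can the $Z_\sigma$ be chosen effective? Our intersections have excess in characteristic $p$, so the method gives no positivity.

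**Question B.** Is there a version of the trace construction for wild inertial types?

**1.5.1. Notation and conventions.** The ring $\mathcal O$ is the ring of integers of a large finite extension of $\mathbb Q_p$, with uniformizer $\varpi$. We put $\mathbb F=\bar{\mathbb F}_p$, and a subscript $\mathbb F$ denotes the geometric special fibre. All functors of $p$-adic Hodge theory are covariant, and the cyclotomic character has weight $1$.

Chow groups have rational coefficients. We use refined Gysin maps, localization and Riemann–Roch for quotient stacks [Fu, EdG], and proper pushforward for stacks [BaS].

## 2. Crystals with tame descent data

### 2.1. Tame types

**2.1.1. The apartment.** Let $\pi$ be a uniformizer of $F$, with Eisenstein polynomial $E_F$ of degree $\nu$. Choose a Galois extension $L=F'(\pi_L)$ which splits $G$, where $F'/F$ is unramified, $\pi_L^e=\pi$ and $p\nmid e$. Put $\Delta=\operatorname{Gal}(L/F)$. There are finitely many tame types, and we take $e$ large enough that all of them are trivial on $I_L$.

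Let $\mathfrak S=W(k_L)[[u]]$, with $\varphi(u)=u^p$, $E=E_F(u^e)$ and $\delta(u)=(\delta\pi_L/\pi_L)u$ for $\delta\in\Delta$. For an $\mathcal O$-algebra $A$, a subscript $A$ denotes the completed tensor product over $\mathbb Z_p$. Thus $\mathfrak S_A=\prod_jA[[u]]$, where $j$ runs over the embeddings $k_L\to\mathbb F$.

Over $\mathbb F$ we have the twisted loop group $\mathcal G(A)=\widehat G(\mathfrak S_A[1/u])^\Delta$. Let $T$ be the neutral component of $(\prod_j\widehat T)^\Delta$, and put
$$\mathcal A=X_*(T)_{\mathbb R},\qquad S=\operatorname{Sym}X^*(T)_{\mathbb Q}.$$

A weight of $\mathbf G$ is a $\Delta$-invariant tuple $\lambda=(\lambda_\kappa)$ of cocharacters of $\widehat T$, indexed by the embeddings $\kappa:L\to\bar{\mathbb Q}_p$. Put
$$\bar\lambda=\Big(\frac1e\sum_{\kappa\mid j}\lambda_\kappa\Big)_j\in\mathcal A.$$
These elements form a lattice $\Lambda$. It is the character lattice of the standard torus $\underline T\subset\underline G$, and $\lambda\mapsto\bar\lambda$ is restriction of characters. The roots of $\underline G$ are the non-divisible restrictions of roots of $\mathbf G$.

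Let $W_0$ be the Weyl group of $\underline G$. The Iwahori–Weyl group of $\mathcal G$ acts on $\mathcal A$ through $\widetilde W=\Lambda\rtimes W_0$. We write $t^\mu$ for the translation by $\mu$, and $W_x$ for the stabilizer of $x\in\mathcal A$.

Frobenius acts on $T$ and $S$ by permuting the indices $j$, and on $\mathcal A$ by $p$ times this permutation. It induces an endomorphism $\varphi$ of $\widetilde W$. On $\Lambda$ this is pullback by the Frobenius of $\underline T$.

For $x\in\frac1eX_*(T)$, let $\mathfrak M_x$ be the $\Delta$-equivariant $\widehat G$-torsor over $\mathfrak S_{\mathcal O}$ spanned by $u^{ex}$. Then $\varphi^*\mathfrak M_x=\mathfrak M_{\varphi x}$. Inertia acts on the fibres at $u=0$, one for each $j$. By the classification of twisted semisimple conjugacy classes [Lin, §2.4], the possible actions correspond to $\widetilde W$-orbits of points $x$.

A tame type $\tau$ therefore gives a point $x$ for which all these actions are conjugate to $\tau$. The point $\varphi x$ has the same property, so $\varphi x\in\widetilde Wx$.

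**2.1.2. Definition.** For $w\in W_0$ put
$$T_w=\{s\in\underline T(\mathbb F):\operatorname{Frob}(s)=w^{-1}s\}.$$
This is the group of rational points of a maximal torus of $\underline G$, and its character group is $\Lambda/(\varphi-w)\Lambda$. Let $\bar V(t^\mu w)$ be the reduction of the Deligne–Lusztig character of $(T_w,\mu)$, with the sign which makes its degree positive.

Let $x$ correspond to $\tau$. Let $\Pi_x\in S$ be the product of a system of positive roots of the reductive quotient of $\mathcal G$ at $x$. Frobenius identifies the reductive quotients at $x$ and $\varphi x$. Hence $\varphi(\Pi_x)/\tilde w(\Pi_x)=\pm1$ whenever $\tilde wx=\varphi x$. We set
$$\bar\sigma(\tau)=\frac1{|W_x|}\sum_{\tilde w\in\widetilde W,\ \tilde wx=\varphi x}\frac{\varphi(\Pi_x)}{\tilde w(\Pi_x)}\,\bar V(\tilde w).$$

For $\tau_0$ we have $x=0$. The formula is then the usual expression of the trivial character as an average of Deligne–Lusztig characters. For $\mathrm{GL}_n$ it gives the semisimple character of [DL, §10], which is the usual crystalline type.

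### 2.2. The logarithmic Breuil–Kisin groupoid

**2.2.1. Notation.** Let $\mathfrak S^{(\bullet)}$ be the Čech nerve of $\mathfrak S$ in the logarithmic prismatic site of $\mathcal O_L$ [DuL, §5]. Explicitly,
$$\mathfrak S^{(1)}=\mathfrak S[\xi]\{z\}^\wedge,\qquad z=\frac{\xi-1}E,\qquad\varphi(\xi)=\xi^p,$$
with structure maps $p_1(u)=u$ and $p_2(u)=u\xi$. The group $\Delta$ acts and fixes $\xi$.

These rings are $(p,u)$-completely flat over $\mathfrak S$, and their formation commutes with base change of prisms [BS22, Proposition 3.13]. Let $I\subset\mathfrak S^{(1)}$ be the augmentation ideal.

**2.2.2. Lemma.**

1. *The cosimplicial ring $\mathfrak S^{(\bullet)}/(p,u)$ is the cobar construction of the divided power additive group $\mathbb G_a^\sharp$ over $k_L$. In particular, its $1$-cocycles are $k_Lz$, and its $H^2$ is zero.*
2. *We have $\varphi(I)\subset EI$. Modulo $(p,u)$, the element $\varphi(z)/E$ is a nonzero scalar multiple of $z$.*

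*Proof.* Put $c=E(0)$, which is $p$ times a unit. Modulo $u$ we have $\xi=1+cz$ and
$$\varphi(z)=\frac{(1+cz)^p-1}{\varphi(c)}\in pzW(k_L)[z].$$
So $z$ has divided powers in $\mathfrak S^{(1)}/u$, by [BS22, Lemma 2.35]. Conversely, this formula defines a Frobenius lift on the divided power algebra. Hence $\mathfrak S^{(1)}/u$ is the completed divided power algebra on $z$.

The coordinate $c^{-1}\log(1+cz)$ is congruent to $z$ modulo $p$, and it identifies the group law with that of $\mathbb G_a^\sharp$. The dual algebra of $\mathbb G_a^\sharp$ is a power series ring in one variable. This gives (1).

The displayed formula also gives the last assertion of (2). For $p=2$, note that $z^2$ is divisible by $2$.

The ring $\mathfrak S^{(1)}/E$ is $p$-torsion free, and $\varphi^n(E)\varphi^n(z)=\xi^{p^n}-1$ vanishes in it. So $\varphi^n(z)$ vanishes in it for $n\geq1$. The ideal $I$ is topologically generated by $z$ and its iterates under the $\delta$-structure. These are rational polynomials in the $\varphi^n(z)$ without constant term. Hence $\varphi(I)\subset I\cap(E)=EI$. ∎

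**2.2.3. Cocycles.** A crystal structure on $\mathfrak M_x$ is a $\Delta$-invariant cocycle $\varepsilon\in\widehat G(\mathfrak S^{(1)}_A)$. A change of basis $g$ replaces it by $\varepsilon^g=p_1(g)^{-1}\varepsilon\,p_2(g)$. Let $P_x=\operatorname{Aut}(\mathfrak M_x)$. Define functors of cocycles on $\varpi$-nilpotent algebras by
$$\mathcal C_x=\{\varepsilon\equiv1\bmod u\},\qquad \mathcal C'_x=\{\varepsilon\equiv1\bmod uE\}.$$
Both are stable under $P_x$. Their *truncations* are defined by taking cocycles modulo a power of $u$, respectively modulo a monomial in $u$ and $E$.

**2.2.4. Lemma.** *These truncations are towers of torsors under vector groups over $\operatorname{Spf}\mathcal O$. In particular they are formal affine spaces.*

*Proof.* Pass from an ideal $J$ to $J'=uJ$ or $J'=EJ$. The kernel of the reduction map on cochains is central, so lifting is governed by the complex
$$C^\bullet=(\operatorname{Lie}\widehat G\otimes J\mathfrak S_{\mathcal O}^{(\bullet)}/J')^\Delta.$$
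Taking $\Delta$-invariants is exact, by tameness and Galois descent.

The terms of $C^\bullet$ are flat. Its reduction modulo $\varpi$ is a finite iterated extension of copies of the complex in Lemma 2.2.2(1). By Nakayama's lemma, $H^2$ vanishes after every base change, and $Z^1$ is finite free, commutes with base change, and has the same rank as $C^0$. Thus cocycles lift, and their lifts form a torsor under $Z^1$. ∎

### 2.3. Frobenius descent

**2.3.1. Notation.** Work over $\mathbb F$. Let $B_x^n$ be the quotient stack of $\mathcal C_x$ modulo $u^n$ by $P_x$ modulo $u^n$. Let $B_x'^{\,n}$ be the quotient stack of $\mathcal C'_x$ modulo $u^nE$ by $P_x$ modulo $u^n$.

**2.3.2. Proposition.** *Frobenius pullback is an isomorphism $B_x^n\to B_{\varphi x}'^{\,pn}$.*

*Proof.* The map is defined by Lemma 2.2.2(2). Write $\mathfrak g_n$ and $\mathfrak g'_n$ for the $n$-th congruence quotients of $P_x$ and $P_{\varphi x}$.

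The map $B_x^{n+1}\to B_x^n$ is a torsor under the Picard stack of the complex $\mathfrak g_n\to\mathfrak g_nz$, whose differential is zero. The map $B_{\varphi x}'^{\,n+1}\to B_{\varphi x}'^{\,n}$ is a torsor under the Picard stack of $\mathfrak g'_n\to\mathfrak g'_nEz$. Here the differential is multiplication by $n$, because $\xi^n-1\equiv nEz\bmod E^2$. So this second map is an isomorphism when $p\nmid n$.

By Lemma 2.2.2(2), Frobenius identifies the first complex for $n$ with the second complex for $pn$. Finally, $B_x^1$ and $B_{\varphi x}'^{\,1}$ are the classifying stacks of the reductive quotients, which Frobenius identifies. The result follows by induction on $n$. ∎

## 3. Correspondences and their traces

In this section we work over $\mathbb F$.

### 3.1. Levels

**3.1.1. Definition.** For any $x\in\mathcal A$, let $P_x\subset\mathcal G$ be its stabilizer. Call $x$ *generic* if $W_x=1$. In that case $P_x$ depends only on the alcove of $x$.

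For $r\geq0$, let $K_{x,r}\subset\widehat G(\mathfrak S_A^{(1)}[1/u])$ be the Moy–Prasad group of elements of positive depth at least $r$. It is generated, in the $j$-th factor, by

- the groups $U_\gamma(u^i\mathfrak S^{(1)}_A)$ for which $i/e-\gamma(x_j)$ is positive and at least $r$;
- the torus elements congruent to $1$ modulo $u^i$, where $i/e$ is positive and at least $r$.

A *level* is a pair $\mathbf a=(x,K)$, where $K=K_{y,r}$, $0\le r\le\nu$, and $P_x$ fixes $y$. We abbreviate $(x,K_{x,r})$ to $(x,r)$. Let $\mathcal C_K$ be the space of $\Delta$-invariant cocycles in $K$.

Since $\xi\equiv1\bmod u^{e\nu}$, we have $p_1(g)^{-1}p_2(g)\in K_{y,\nu}$ for $g\in P_y$. This can be checked on root groups and on the normalizer of the torus. So $P_x$ acts on $\mathcal C_K$, and we put $B_{\mathbf a}=[\mathcal C_K/P_x]$.

For $x\in\frac1eX_*(T)$, the change of basis $u^{ex}$ identifies $\mathcal C_x$ with $\mathcal C_{K_{x,0}}$. It identifies $\mathcal C'_x$ with the cocycles in $K_{x,\nu+1/e}\,\xi^{-ex}\subset K_{x,\nu}$.

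The proof of Lemma 2.2.4 applies to the depth filtration. It shows that
$$\mathcal C_K,\qquad \mathcal C_K\cap\mathcal C_{K'},\qquad \mathcal C'_x\cap\mathcal C_{K_{y,0}}$$
are towers of affine bundles over a point. Each has one coordinate for every affine root, real or imaginary and counted with multiplicity, which occurs in the relevant group. Truncating in depth gives smooth quotient stacks $B_{\mathbf a}^n$ of finite type.

**3.1.2. Correspondences.** For $\mathbf a=(x,K)$, $\mathbf b=(x',K')$ and $i\in\{0,1\}$, put
$$H^i_{\mathbf a,\mathbf b}=\big[\{(\varepsilon,g)\in\mathcal C_K\times\mathcal G/P_{x'}:\varphi^i(\varepsilon)^g\in\mathcal C_{K'}\}\big/P_x\big].$$
Here $P_x$ acts on the second factor through $\varphi^i$. For $i=1$ we only use the levels $(x,0)$ with $x\in\frac1eX_*(T)$, and we denote them by $x$.

This stack maps to $B_{\mathbf a}$ and to $B_{\mathbf b}$. Once $g$ is bounded, it is pulled back from a stack which is projective over $B_{\mathbf a}^n$, for large $n$. For any given $n'$, that stack maps to $B_{\mathbf b}^{n'}$ if $n$ is large enough.

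By homotopy invariance, its Chow group does not depend on $n$. Let $\mathsf H^i(\mathbf a,\mathbf b)$ be the colimit of these groups over all bounds. We grade it by dimension minus $\dim B_{\mathbf a}^n$.

The composite $c*c'$ of two classes is defined in the usual way. We apply the Gysin map of the diagonal of $B_{\mathbf b}^{n'}$ to $c\times c'$, and push forward along the projective map which forgets the middle lattice. Composition is associative, and it adds degrees and Frobenius exponents.

### 3.2. Localization

**3.2.1. Definition.** Let $c\in\mathsf H^i(\mathbf a,\mathbf b)$. Restrict $c$, as a $T$-equivariant class, to the fibre over a $T$-fixed point of $\mathcal C_K$. If $i=1$, we identify $T$ with $\varphi(T)$, so that $T$ acts on $\mathcal G/P_{x'}$ in the standard way.

The resulting class in $\mathrm{CH}^T(\mathcal G/P_{x'})$ is independent of the fixed point, by homotopy invariance. By the localization theorem it equals $\sum_{w\in\widetilde W/W_{x'}}c_w[w]$, with $c_w\in\operatorname{Frac}S$. Let $e_{x'}$ be the averaging idempotent of $W_{x'}$, and put
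$$\operatorname{loc}(c)=\sum c_w\,w\,e_{x'}\in\operatorname{Frac}(S)\rtimes\widetilde W.$$
If $c'$ has Frobenius exponent $i'$, then
$$\operatorname{loc}(c*c')=\varphi^{i'}(\operatorname{loc}c)\cdot\operatorname{loc}(c').\tag{1}$$
Indeed, the localization theorem already applies on the fibre of the first correspondence. Each fixed point $w$ of that fibre gives a $T$-fixed point of $\mathcal C_{K'}$. The class of $c'$ over this point is the $\varphi^{i'}(w)$-translate of $\operatorname{loc}(c')$.

After enlarging $e$, we fix $o\in\frac1eX_*(T)$ such that $o$ and $\varphi o$ are generic.

**3.2.2. Proposition.** *The $S$-module $\mathsf H^1(o,o)$ is free, and $\operatorname{loc}$ is injective on it. Its image $\mathsf M$ contains $\operatorname{loc}\mathsf H^0((\varphi o,\nu),(o,0))$.*

*Proof.* By Proposition 2.3.2, we may replace $H^1_{o,o}$ by
$$\big[\{(\varepsilon,g)\in\mathcal C'_{\varphi o}\times\mathcal G/P_o:\varepsilon^g\in\mathcal C_o\}\big/P_{\varphi o}\big].$$
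Gysin restriction along $\mathcal C'_{\varphi o}\subset\mathcal C_{K_{\varphi o,\nu}}$ now gives the last assertion.

Stratify by Schubert cells. The stratum of $w\in\widetilde W$ is
$$\big[\mathcal C'_{\varphi o}\cap\mathcal C_{K_{wo,0}}\big/P_{\varphi o}\cap P_{wo}\big].$$
By 3.1.1, its Chow group is generated over $S$ by its fundamental class. So the closures of the strata generate $\mathsf H^1(o,o)$.

Their localizations are triangular for the Bruhat order. The leading coefficient for $w$ is the Euler class of the normal space of $\mathcal C'_{\varphi o}\cap\mathcal C_{K_{wo,0}}$ in $\mathcal C'_{\varphi o}$, divided by the Euler class of the Schubert cell. Only real affine roots occur in this normal space, so the coefficient is nonzero. The generators therefore have linearly independent localizations. ∎

### 3.3. Traces

**3.3.1. Fixed points.** For a class on a correspondence $C\to M\times M$, with $M$ a smooth quotient stack, the Gysin map of the diagonal gives a class on the fixed stack $C\times_{M\times M}M$.

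Let $C$ and $D$ be correspondences in opposite directions between $M$ and $M'$. The fixed stacks of the two composites are the same. So are the two fixed classes, because both are the pullback of the product class along the diagonal of $M\times M'$. We call this property *cyclicity*.

Frobenius multiplies depth by $p$, while a bounded $g$ changes it by a bounded amount. So for large $n$, a bounded part of $H^1_{x,x}$ is a correspondence from $B_x^n$ to $B_x^{n+1}$. Apply cyclicity to this correspondence and the graph of $B_x^{n+1}\to B_x^n$. It follows that the fixed stack and the fixed class are independent of $n$.

The fixed stack is therefore of finite type, and it classifies triples $(\mathfrak M,\varepsilon,\varphi_{\mathfrak M})$. Here $(\mathfrak M,\varepsilon)$ is a point of $B_x$, and $\varphi_{\mathfrak M}:\varphi^*\mathfrak M[1/E]\cong\mathfrak M[1/E]$ is a bounded isomorphism compatible with $\varepsilon$ and $\Delta$.

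**3.3.2. Étale realization.** Let $\iota:\mathfrak S\to A_{\rm inf}$ send $u$ to $[\pi_L^\flat]$. For $\gamma\in\operatorname{Gal}_F$ with image $\delta\in\Delta$, the map $\gamma\iota\delta^{-1}$ sends $u$ to $[\pi_L^\flat][\xi_\gamma]$, with $\xi_\gamma\in\mathbb Z_p(1)$. So there is an evaluation map $\operatorname{ev}_\gamma:\mathfrak S^{(1)}\to A_{\rm inf}$ with $\xi\mapsto[\xi_\gamma]$.

The action of $\Delta$ and the elements $\operatorname{ev}_\gamma(\varepsilon)$ turn a triple into an étale $(\varphi,\operatorname{Gal}_F)$-module with ${}^LG$-structure. By [EG, §2.7], this is a point of $\mathcal X$. The construction works over any $\varpi$-nilpotent algebra of finite type.

**3.3.3. Lemma.** *The map from the fixed stack to $\mathcal X$ is representable and proper.*

*Proof.* A point of $\mathcal X$ has an underlying $\Delta$-equivariant étale $\varphi$-module over $\mathfrak S_A[1/u]$. Its lattices of type $x$ and bounded height form a projective scheme. For $\mathrm{GL}_n$ this is [PR]. The general case is a closed subscheme of that one, because $\mathrm{GL}_n/\widehat G$ is affine and the type is locally constant. We show that the fixed stack is closed in this stack of lattices.

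*Claim.* Let $Q$ be an $A$-module and $g\in\mathrm{GL}_n(\mathfrak S_A[1/u])$. Let $D$ be a matrix over $(\mathfrak S^{(1)}\widehat\otimes Q)[1/u]$ with $D=p_1(g)^{-1}\varphi(D)p_2(g)$. If $\operatorname{ev}_\gamma(D)=0$ for all $\gamma\in\operatorname{Gal}_L$, then $D=0$.

Put $\Omega=\mathfrak S^{(1)}/p$. A point of the Berkovich spectrum of $\Omega[1/u]$ gives a map $\Omega\to\mathcal O_{C'}$, where $C'$ is a complete algebraically closed extension of $\mathbb C_p^\flat$. This lifts to a $\delta$-map $\mathfrak S^{(1)}\to W(\mathcal O_{C'})$. The image of $\xi$ is a Teichmüller element congruent to $1$ modulo $E$, so it comes from $\mathbb Z_p(1)$. The map $\gamma\mapsto\xi_\gamma$ is onto $\mathbb Z_p(1)$, since the polynomials $X^{p^n}-\pi_L$ are irreducible. Thus an element of $\Omega[1/u]$ which is killed by all the $\operatorname{ev}_\gamma$ has spectral radius zero.

Expand $D$ in an $\mathbb F_p$-basis of $Q$. The coefficients tend to zero, and each has spectral radius zero. Hence $\operatorname{val}_u(\varphi^nD)/p^n\to\infty$. Iterating the equation for $D$ gives $\operatorname{val}_u(D)\ge\operatorname{val}_u(\varphi^nD)-O(p^n)$. This proves the claim.

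With $Q=A$, the claim shows that the Galois action determines $\varepsilon$. So the map to the stack of lattices is a monomorphism. With $A$ a discrete valuation ring and $Q=\operatorname{Frac}(A)/A$, it shows that $\varepsilon$ extends over $A$ whenever the lattice and the Galois action do. So the map is a proper monomorphism, that is, a closed immersion. ∎

**3.3.4. Definition.** For $c\in\mathsf H^1(x,x)$ of degree $d$, let $\operatorname{Tr}(c)\in\mathrm{CH}_d(\mathcal X_{\rm red})$ be the pushforward of the fixed class.

Let $b\in\mathsf H^0(x,y)$ and $c\in\mathsf H^1(y,x)$ have total degree $d$. Then
$$\operatorname{Tr}(b*c)=\operatorname{Tr}(c*b).\tag{2}$$
This follows from cyclicity, since the two lattices at a fixed point have the same étale realization.

### 3.4. Crossing walls in a twisted loop group

**3.4.1. Elementary correspondences.** For an affine root $a$, write $\dot a\in S$ for its $T$-weight and $s_a$ for its reflection. Let $x$ be generic. We use three kinds of classes with Frobenius exponent $0$.

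- (E1) From $(x,K)$ to $(x,K')$, the cycle $(\mathcal C_K\cap\mathcal C_{K'})\times\{1\}$. Its localization is the product of the $\dot a$ for which $a$ occurs in $K$ but not in $K'$. We say that these affine roots are *lost*.
- (E2) For $w\in\widetilde W$, the graph of the isomorphism from $(wx,wK)$ to $(x,K)$. Its localization is $w$.
- (E3) Let $y$ be a general point of a wall $a=0$ of the alcove of $x$, and let $K=K_{y,r}$. From $(x,K)$ to itself, take $\mathcal C_K\times\mathbb P^1$, where $\mathbb P^1$ is the Schubert curve of $s_a$. Up to sign, its localization is $D_a=\dot a^{-1}(1-s_a)$.

In the situation of (E3), we therefore have classes from $(x,K)$ to $(s_ax,K)$ with localizations $s_a$, $D_a=-D_as_a$, and $1=s_a+\dot aD_a$.

**3.4.2. Lemma.** *Let $x,x'$ be generic, and let $r=0$ or $r=\nu$. Every element of $\widetilde W$ is the localization of a class of degree $0$ from $(x,r)$ to $(x',r)$.*

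*Proof.* For these values of $r$, the level $(x,r)$ depends only on the alcove of $x$. By (E2), it suffices to realize the reflection in each wall of that alcove.

Pass from $K_{x,r}$ to $K_{y,r}$ by (E1), apply (E3), and return by (E1). If $r=0$, one affine root is lost at the first step, and we get $\pm\dot aD_a=\pm(1-s_a)$. If $r=\nu$, one is lost at the last step, and we get $\pm D_a\dot a=\pm(1+s_a)$. Since the identity class has localization $1$, we get $s_a$ in both cases. ∎

Let $W$ be the absolute Weyl group of $\mathbf G$. Let $\Pi\in S$ be the product of the restrictions to $T$ of the $d$ positive roots of the dual group of $\mathbf G$. Define
$$\Theta_\lambda=\Pi^{-1}\sum_{w\in W}\operatorname{sgn}(w)\,t^{\overline{w\lambda}},\qquad \Theta=\Theta_\eta=\Pi^{-1}t^{\bar\eta}\prod_{\gamma>0}(1-t^{-\bar\gamma}).$$
The last product is over the positive roots of $\mathbf G$.

The numerator and the denominator of $\Theta_\lambda$ transform under $W_0\subset W$ by the same sign. So $\Theta_\lambda$ is central in $\operatorname{Frac}(S)\rtimes\widetilde W$. By Weyl's character formula,
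$$\Theta_\lambda=\Theta\cdot\operatorname{ch}V(\lambda-\eta)|_{\underline T}.\tag{3}$$

For a root $\beta$ of $\underline G$, put $\partial_\beta=(1-t^\beta)^{-1}(1-s_\beta)$. Let $\mathsf E$ be the span of the elements $fw$ and $f\partial_\beta w$, for $f\in\mathbb Q[\Lambda]$, $w\in W_0$ and all roots $\beta$. It is a $\mathbb Q[\widetilde W]$-bimodule, because
$$\partial_\beta f=f\partial_\beta+\partial_\beta(f)s_\beta.\tag{4}$$

**3.4.3. Proposition.** *We have $\Theta\mathsf E\subset\mathsf M$.*

*Proof.* The $S$-module $\mathsf M$ is free, so we may check the inclusion after localizing at a height one prime $\mathfrak p$ of $S$. Put
$$\mathsf N=\operatorname{loc}\mathsf H^0((\varphi o,\nu),(o,0))\subset\mathsf M.$$
By Lemma 3.4.2, $\mathsf N$ is a $\mathbb Q[\widetilde W]$-bimodule. By the same lemma, it is unchanged if we replace $\varphi o$ and $o$ by any two generic points.

*Step 1: classes attached to paths.* Take a straight path in $\mathcal A\times[0,\nu]$ from $(x,\nu)$ to $(x',0)$, with $x$ and $x'$ generic, which meets the walls one at a time. Between consecutive walls we use (E1). No imaginary root is lost, since the depth decreases. At each wall we may use either $1$ or $D_a$. The product lies in $\mathsf N$.

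Using $1$ at every wall, we see that $\mathsf N$ contains a product of roots. This settles the case where $\mathfrak p$ contains no root.

Now let $\mathfrak p=(\alpha)$, where $\alpha$ is a non-divisible root of $T$. Let $\beta$ be a root of $\underline G$ with $s_\beta=s_\alpha$, and put $t=t^\beta$. Use $D_a$ at the walls $a_1,\dots,a_q$ parallel to $\ker\alpha$, and use $1$ at all other walls.

Lost roots which are not proportional to $\alpha$ contribute factors $f\in S\smallsetminus\mathfrak p$. We may replace each such factor by $f\cdot s_\alpha(f)$, which commutes with all the $D_{a_i}$. So these factors can be dropped in $\mathsf N_{\mathfrak p}$.

We have $s_{a_i}D_{a_i}=D_{a_i}$. From the description in Step 2 we also have $s_{a_i}s_{a_{i+1}}=t^{\pm1}$. Hence, up to a nonzero scalar,
$$D_{a_i}\,\alpha^l\,D_{a_{i+1}}=\alpha^{l-1}\big(1-(-1)^lt^{\pm1}\big)D_{a_{i+1}}.\tag{5}$$

*Step 2: the affine roots in the direction $\alpha$.* In the factor of $T$ on which $\alpha$ is nontrivial, the roots of $\widehat G$ which restrict to $\alpha$ form one inertia orbit. There are two cases. In each, $y$ denotes a suitable multiple of $\alpha$, viewed as a function on $\mathcal A$.

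- (R) $2\alpha$ is not a root. Let the orbit have size $l$, and put $m=l\nu$. The affine roots are $\frac\nu m(\pm y+\mathbb Z)$, and $t$ shifts $y$ by $\pm2$. Put $\Theta_\alpha=\alpha^{-m}(1-t)^m$.
- (N) $2\alpha$ is a root, as happens for odd ramified unitary groups. The orbit has size $2l$, and the roots which restrict to $2\alpha$ form an orbit of size $l$. Put $m=l\nu$. The affine roots are $\frac\nu{2m}(\pm y+\mathbb Z)$ and $\frac\nu{2m}(\pm2y+1+2\mathbb Z)$, and $t$ shifts $y$ by $\pm1$. Put $\Theta_\alpha=\alpha^{-3m}(1-t)^{2m}(1-t^2)^m$.

In both cases $\Theta\in\Theta_\alpha S_{\mathfrak p}[\Lambda]$. The same holds for $\Theta/(1-t^{\beta'})$ if $\beta'\ne\pm\beta$. So it suffices to show that $\Theta_\alpha$ and $\Theta_\alpha\partial_\beta$ lie in $\mathsf N_{\mathfrak p}$.

*Step 3: case (R).* Rescale the depth $r$ so that it runs from $m$ to $0$. Take a path on which $y$ runs from $-\epsilon$ to $m-1+\epsilon$, for small $\epsilon>0$. It crosses $m$ parallel walls. No parallel affine root is lost, because $r+y$ and $r-y$ both decrease.

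By (5), $\mathsf N_{\mathfrak p}$ contains
$$\alpha^{-m}(1-t)^{m-1}(1-s),$$
where $s$ is the reflection in the last wall. By shifting the path we can take $s=s_\beta$ or $s=ts_\beta$. The first choice gives $\Theta_\alpha\partial_\beta$. Since $(1-ts_\beta)-t(1-s_\beta)=1-t$, we also get $\Theta_\alpha$.

*Step 4: case (N).* Rescale $r$ so that it runs from $2m$ to $0$. Let $y$ run from $-\epsilon$ to $2m-1+\epsilon$. The path crosses $4m-1$ parallel walls, at the points of $\frac12\mathbb Z$.

Again no affine root $\pm y+n$ is lost, and no affine root $2y+n$ is lost. The root $-2y+n$, with $n$ odd, is lost when $2y+r$ passes $n$. The function $2y+r$ runs from $2m-2\epsilon$ to $4m-2+2\epsilon$, with slope less than $2$ in $y$. So exactly $m-1$ roots are lost. They are lost between the first and the last wall, and at most one is lost between any two consecutive parallel walls.

By (5), $\mathsf N_{\mathfrak p}$ contains
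$$\alpha^{-3m}(1-t)^{3m-1}(1+t)^{m-1}(1-s)=\frac{\Theta_\alpha}{1-t^2}(1-s).$$
By shifting $y$ by integers we can take $s=s_\beta$ or $s=t^2s_\beta$. Multiplying the first element by $1+t$ gives $\Theta_\alpha\partial_\beta$. Since $(1-t^2s_\beta)-t^2(1-s_\beta)=1-t^2$, we also get $\Theta_\alpha$. ∎

## 4. Potentially crystalline cycles as traces

Fix $(\lambda,\tau)$. Let $x$ correspond to $\tau$, and choose $w_\tau\in\widetilde W$ with $w_\tau x=\varphi x$.

### 4.1. An integral correspondence

**4.1.1. Notation.** The $\Delta$-equivariant modifications of $\mathfrak M_{\varphi x}$ along $E=0$ form an ind-projective scheme over $\mathcal O$. Its generic fibre is a product of affine Grassmannians of $\widehat G$. The factors are indexed by the embeddings $\kappa$ modulo $\Delta$, and their loop variables are $v_\kappa=u-\kappa(\pi_L)$.

Let $\mathrm{Gr}^\lambda$ be the flat closure of the Schubert variety of $\lambda$. Types are locally constant, so all its points are torsors of type $x$. Let $\mathcal C'_N$ be the truncation of $\mathcal C'_{\varphi x}$ modulo $(uE)^N$, with $N$ large relative to $\lambda$.

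**4.1.2. Lemma.** *In the generic fibre of $\mathcal C'_N\times\mathrm{Gr}^\lambda$, consider the pairs $(\varepsilon,g)$ such that $g$ is in position exactly $\lambda$ and $\varepsilon^g$ has no pole. They form a closed subspace which is smooth of relative dimension $d$ over the first factor. Its fibre over $\varepsilon=1$ is the product of the flag varieties $\widehat G\cdot v_\kappa^{\lambda_\kappa}$.*

*Proof.* Modulo $E$, the element $z$ takes infinitely many values under the maps $\operatorname{ev}_\gamma$. So $\mathcal O_L[z]$ injects into $\mathfrak S^{(1)}/E$. Also $p_2(E)/E\equiv1+uE'(u)z\bmod E$.

Consider the complex in the proof of Lemma 2.2.4 for the layer $E^i/E^{i+1}$, with $i\ge1$. By the preceding remarks, $C^0\to Z^1$ is injective. The two modules have the same rank, so the map is bijective after inverting $p$. Thus, on the generic fibre, $\varepsilon$ modulo $E^N$ is trivialized by a unique change of basis congruent to $1$ modulo $E$. We may therefore assume that $\varepsilon=1$.

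The condition is now that $g$ is fixed by the substitutions $v_\kappa\mapsto v_\kappa(1+c_\kappa z)$, where $c_\kappa=uE/v_\kappa$ is a unit. Differentiating at $z=0$ shows that $g$ is fixed by infinitesimal loop rotation. The fixed scheme of loop rotation is the disjoint union of the orbits $\widehat G\cdot v_\kappa^\mu$. Conversely, these orbits satisfy the condition. Since $\lambda$ is regular, its orbits are full flag varieties. ∎

**4.1.3. Construction.** Let $H'\subset\mathcal C'_N\times\mathrm{Gr}^\lambda$ be the flat closure of this subspace. It is stable under $P_{\varphi x}$. On $H'$ the cocycle $\varepsilon^g$ has no pole and is trivial modulo $u$, because these closed conditions hold on the generic fibre.

Pull back $H'$ along Frobenius. We get a correspondence $H$ from $[\mathcal C_x/P_x]$ to itself, over $\operatorname{Spf}\mathcal O$. The map from $\mathcal C_x$ to the quotient of $\mathcal C'_N$ by the truncated gauge group is flat modulo $\varpi$, by Proposition 2.3.2. Hence it is flat, and $H$ is flat over $\mathcal O$. Put
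$$c(\lambda,\tau)=[H_{\mathbb F}]\in\mathsf H^1(x,x).$$
This class has degree $d$. Let $\mathcal S$ be the derived fixed stack of $H$. When speaking of its points or local rings, we mean those of its classical truncation.

**4.1.4. Local equations.** Over $\mathcal O$, the correspondence $H$ is only $\varpi$-adically contracting. So we check that $\mathcal S$ is still defined by finitely many equations.

Let $Y$ be the stack of Breuil–Kisin torsors of type $x$ whose Frobenius lies in $\mathrm{Gr}^\lambda$. It is a $\varpi$-adic formal stack of finite type, by the argument of [PR, §2]. Take a smooth affine chart $U\to Y$ on which the torsor is trivialized. Its Frobenius is then given by an element $g$.

The correspondence $H$ defines a flat closed formal subscheme $H_U\subset U\times\mathcal C_x$. The pullback $\mathcal S_U$ is the derived locus in $H_U$ where $\varepsilon=\varphi(\varepsilon)^g$. In coordinates $c_1,c_2,\dots$ on $\mathcal C_x$, ordered by depth, the equations have the form $c_i=\Phi_i$.

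Choose a large truncation level $n$, with coordinates $c_1,\dots,c_m$. Modulo $\varpi$, the scheme $H_U$ is pulled back from this level, and for $i>m$ the function $\Phi_i$ involves only $U$ and earlier coordinates. So the equations with $i>m$ form a regular sequence modulo $\varpi$, and they eliminate the variables $c_i$ with $i>m$.

Their zero locus in $H_U$ is therefore flat and of finite type over $\mathcal O$, of pure relative dimension $m+d+\dim(U/Y)$. In it, $\mathcal S_U$ is the derived zero locus of the remaining $m$ equations. The same elimination identifies the derived special fibre of $\mathcal S$ with the derived fixed stack on $B^n_x$ from 3.3.1.

### 4.2. Comparison with deformation rings

**4.2.1. Proposition.** *Let $R=R_{\bar\rho}$. Then $\mathcal S\times_{\mathcal X}\operatorname{Spf}R$ is the completion of a projective $R$-scheme $\mathcal S_R$, and $\mathcal S_R[1/p]=\operatorname{Spec}R_{\bar\rho}^{\lambda,\tau}[1/p]$.*

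*Proof.* The proof of Lemma 3.3.3 shows that $\mathcal S$ is closed in the stack of lattices of bounded height, since this can be checked modulo $\varpi$. Formal GAGA gives $\mathcal S_R$. By [Ki08, Proposition 1.6.4], the scheme of lattices of bounded height becomes a closed subscheme of $\operatorname{Spec}R[1/p]$ after inverting $p$. The same is then true of $\mathcal S_R$.

Consider a point of $\mathcal S_R$ with values in a finite flat $\mathcal O$-algebra. We have $\varepsilon\equiv1\bmod uI$. Let $\mu=[\epsilon]-1\in A_{\rm inf}$ be Fontaine's element. By Lemma 2.2.2(2), $\operatorname{ev}_\gamma(I)\subset\varphi^{-1}(\mu)A_{\rm inf}$. Hence
$$(\gamma-1)\mathfrak M\subset u\varphi^{-1}(\mu)\,\mathfrak M\otimes A_{\rm inf}\qquad(\gamma\in\operatorname{Gal}_L).$$
A Breuil–Kisin module with such a Galois action is the module attached to a lattice in a crystalline representation [Gao, Proposition 7.1.10].

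The Hodge type is the position of $\mathfrak M$ relative to $\varphi^*\mathfrak M$, and the inertial type is the action on $\mathfrak M/u$. So they are $\lambda$ and $\tau$. Every Artinian point of $\mathcal S_R[1/p]$ over a closed point comes from such a finite flat point. Thus $\mathcal S_R[1/p]$ is a closed subscheme of $\operatorname{Spec}R^{\lambda,\tau}_{\bar\rho}[1/p]$.

Conversely, let $\rho$ be a lift of type $(\lambda,\tau)$. Lattices in crystalline representations of $\operatorname{Gal}_L$ are tensor equivalent to prismatic $F$-crystals on $\mathcal O_L$ [BS23, Theorem 5.6]. Evaluation on $\mathfrak S$ gives a $\widehat G$-torsor [Pap, §5], and full faithfulness gives the action of $\Delta$.

The descent datum is defined over the non-logarithmic self-product. That ring is generated as a $\delta$-algebra by $(p_2(u)-u)/E=uz$. So the descent datum is trivial modulo $u$ in $\mathfrak S^{(1)}$. By Lemma 4.1.2, we obtain a point of $\mathcal S_R$ above $\rho$.

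Finally, $R^{\lambda,\tau}_{\bar\rho}[1/p]$ is regular of dimension $d+\dim\widehat G$ [BG]. In particular it is reduced, so the closed immersion is an isomorphism. ∎

**4.2.2. Theorem.** *We have*
$$\operatorname{Tr}c(\lambda,\tau)=Z(\lambda,\tau),\qquad \operatorname{loc}c(\lambda,\tau)=\Theta_\lambda\,w_\tau\,e_x.$$

*Proof.* The complete local rings of $\mathcal S_R$ are versal for $\mathcal S$. By Proposition 4.2.1, the generic fibre of $\mathcal S_U$ is therefore regular of dimension $d+\dim(U/Y)$. So on the generic fibre, the $m$ equations of 4.1.4 are part of a regular system of parameters at each of their common zeros. Hence the higher homology sheaves of $\mathcal O_{\mathcal S}$ are coherent and $\varpi$-power torsion.

The derived reduction modulo $\varpi$ of a torsion coherent sheaf has class zero in the Grothendieck group. Thus the derived special fibre of $\mathcal S$ has the same class as $\mathcal S^{\rm fl}_{\mathbb F}$, where $\mathcal S^{\rm fl}$ is the flat part of $\mathcal S$. Apply Riemann–Roch for refined Gysin maps [Fu, §18.3; EdG] and take the terms of dimension $d$. It follows that the fixed class of $c(\lambda,\tau)$ is $[\mathcal S^{\rm fl}_{\mathbb F}]$.

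The map $\mathcal S_R^{\rm fl}\to\operatorname{Spec}R^{\lambda,\tau}_{\bar\rho}$ is projective, and it is an isomorphism on generic fibres. So it pushes the divisor of $\varpi$ forward to the divisor of $\varpi$ [Fu, Proposition 1.4 and §20.1]. Pushforward of cycles commutes with flat pullback to versal rings. Hence the pushforward of $[\mathcal S^{\rm fl}_{\mathbb F}]$ has the property which defines $Z(\lambda,\tau)$. This proves the first formula.

For the second formula, apply the same argument, $T$-equivariantly, to the derived fibre of $H'$ over $\varepsilon=1$. By Lemma 4.1.2, the restriction of $[H'_{\mathbb F}]$ to this point is the specialization of the class of $\prod_\kappa\widehat G\cdot v_\kappa^{\lambda_\kappa}$.

No root of $\widehat G$ is trivial on $T$. So the $T$-fixed points of this variety are the points $v^{w\lambda}$ with $w\in W$, and the Euler class at $v^{w\lambda}$ is $\operatorname{sgn}(w)\Pi$. This point specializes to the lattice at
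$$\varphi x+\overline{w\lambda}=t^{\overline{w\lambda}}w_\tau x.$$
Specialization is $S$-linear, and the formula follows. ∎

## 5. Twisted traces and Brauer characters

### 5.1. An algebraic lemma

We identify $\mathbb F^\times$ with the roots of unity of order prime to $p$ in $\bar{\mathbb Q}$. An element of $\mathbb Q[\Lambda]^{W_0}$ then defines a function on the semisimple conjugacy classes of $\underline G(\mathbb F_p)$.

**5.1.1. Proposition.** *Let $\zeta$ be a $\mathbb Q$-linear map from $\mathsf E$ to a $\bar{\mathbb Q}$-vector space. Suppose that $\zeta(\varphi(b)m)=\zeta(mb)$ for all $b\in\mathbb Q[\widetilde W]$ and $m\in\mathsf E$. Then there is a linear map $Z$, defined on functions on the semisimple classes of $\underline G(\mathbb F_p)$, such that*
$$\zeta(f\tilde w)=Z\big(f\cdot\bar V(\tilde w)\big)\qquad\text{for }f\in\mathbb Q[\Lambda]^{W_0},\ \tilde w\in\widetilde W.$$

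*Proof.* Extend $\zeta$ linearly over $\bar{\mathbb Q}$. Taking $b=t^\mu$ shows that $f\mapsto\zeta(fw)$ kills the ideal of $\bar{\mathbb Q}[\Lambda]$ generated by the elements $t^{\varphi\mu}-t^{w\mu}$. This is the ideal of the finite set $T_w$. So there are unique vectors $h(w,s)$ with
$$\zeta(fw)=\frac1{|T_w|}\sum_{s\in T_w}f(s)h(w,s).$$
Taking $b\in W_0$ shows that $h$ is invariant under twisted conjugation of the pairs $(w,s)$.

We claim that $h(w,s)=h(s_\beta w,s)$ whenever $\beta(s)=1$. Let $(\mu_i)$ be a basis of $\Lambda$. The elements $t^{\varphi\mu_i}-t^{w\mu_i}$ generate the maximal ideal of the local ring at $s$. So we can write
$$\sum_if_i\,(t^{\varphi\mu_i}-t^{w\mu_i})=(1-t^\beta)f_0,\qquad f_0(s)=1,\tag{6}$$
where $f_0$ and all the $f_i$ vanish on the other points of $T_w\cup T_{s_\beta w}$.

Apply the hypothesis to $m=f_i\partial_\beta w$ and $b=t^{\mu_i}$, and sum over $i$. By (4),
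$$\zeta\big(f_0(1-s_\beta)w\big)=\zeta\Big(\sum_if_i\,\partial_\beta(t^{w\mu_i})\,s_\beta w\Big).$$
Put $\psi=\sum_if_i(s)t^{w\mu_i}(s)\mu_i$. Differentiating (6) at $s$ gives $(\varphi-w)\psi=-\beta$. We also have $\partial_\beta(t^\mu)(s)=-\langle\mu,\beta^\vee\rangle t^\mu(s)$. Therefore
$$\frac{h(w,s)}{|T_w|}=\Big(1+\langle w(\varphi-w)^{-1}\beta,\beta^\vee\rangle\Big)\frac{h(s_\beta w,s)}{|T_{s_\beta w}|}.$$
The factor in parentheses equals $\det(\varphi-s_\beta w)/\det(\varphi-w)$, which is $|T_{s_\beta w}|/|T_w|$. This proves the claim.

Up to twisted conjugation, a pair $(w,s)$ is a rational conjugacy class of maximal tori together with a rational point on the torus. Two maximal tori through the same point are geometrically conjugate under its connected centralizer. The Weyl group of that centralizer is generated by the $s_\beta$ with $\beta(s)=1$. So the claim shows that $h(w,s)$ depends only on the conjugacy class of the corresponding element of $\underline G(\mathbb F_p)$.

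By [DL, Proposition 7.3], the product of $\bar V(t^\mu w)$ with the Steinberg character is the character induced from $(T_w,\mu)$. By Frobenius reciprocity, we may take
$$Z(\chi)=\frac1{|\underline G(\mathbb F_p)|}\sum_{s\ \text{semisimple}}\chi(s)\operatorname{St}(s)h(s).\qquad∎$$

### 5.2. Proof of the identities

**5.2.1. Theorem.** *Theorem 1 holds.*

*Proof.* By Propositions 3.2.2 and 3.4.3, for each $m\in\mathsf E$ there is a unique class in $\mathsf H^1(o,o)$ with localization $\Theta m$. It has degree $d$. Let $\zeta(m)$ be its trace. Since $\Theta$ is central, (1), (2) and Lemma 3.4.2 give $\zeta(\varphi(b)m)=\zeta(mb)$. Let $Z$ be the map given by Proposition 5.1.1.

We now move $c=c(\lambda,\tau)$ from the level $x$ to the level $o$. Choose a generic point $x'$ whose alcove has $x$ in its closure. Then $P_{x'}\subset P_x$ and $\mathcal C_x\subset\mathcal C_{K_{x',0}}$.

The cycle $\mathcal C_x\times P_x/P_{x'}$ is a class from $(x,0)$ to $(x',0)$, and the cycle $\mathcal C_x\times\{1\}$ is a class in the opposite direction. Call them $b_1$ and $b_2$. After rescaling by nonzero rational numbers,
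$$\operatorname{loc}b_1=e_x\Pi_x^{-1},\qquad\operatorname{loc}b_2=\Pi_xe_x.$$
The class $b_1*b_2$ has degree $0$, is supported on the diagonal, and has localization $e_x$. So it is the identity class.

Replacing $x$ by a $\widetilde W$-conjugate, we may assume that $x'=o$. Then $\operatorname{Tr}(c)=\operatorname{Tr}(b_2*c*b_1)$ by (2). By (1) and Theorem 4.2.2,
$$\operatorname{loc}(b_2*c*b_1)=\Theta_\lambda\,\varphi(\Pi_x)\,w_\tau e_x\Pi_x^{-1}=\frac{\Theta_\lambda}{|W_x|}\sum_{\tilde wx=\varphi x}\frac{\varphi(\Pi_x)}{\tilde w(\Pi_x)}\,\tilde w.$$
Together with (3), this gives
$$Z(\lambda,\tau)=Z\big(\bar\sigma(\tau)\otimes\overline{V(\lambda-\eta)}\big).$$
Define $Z_\sigma$ by applying a $\mathbb Q$-linear projection $\bar{\mathbb Q}\to\mathbb Q$ to the coefficients of $Z(\sigma)$. This proves the identities.

Suppose now that both derived groups are simply connected. Every $\mu\in\Lambda$ lifts to a weight of $\mathbf G$. If $\mu$ is dominant, we can make the lift dominant by adding differences of fundamental weights which have the same restriction. The character of the corresponding irreducible representation restricts to one with highest weight $\mu$, of multiplicity one. So these restricted characters span $\mathbb Z[\Lambda]^{W_0}$.

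Every parahoric Serre weight is the restriction of an algebraic representation of $\underline G$. Hence it is an integral combination of the classes $\overline{V(\lambda-\eta)}$. Since $\bar\sigma(\tau_0)=1$, the class $Z_\sigma$ must be the same combination of the cycles $Z(\lambda,\tau_0)$. ∎

## 6. From cycle classes to cycles

### 6.1. A filtration of wild inertia

**6.1.1. Notation.** Put $n=[F:\mathbb Q_p]$. Let $F^t$ be the maximal tame extension of $F$, with Galois group $\Gamma$. Let $N_1=\operatorname{Gal}_{F^t}$, and let $N_2\subset N_1$ be the subgroup which fixes the $p$-th roots of all units of $F^t$. Both subgroups are normal in $\operatorname{Gal}_F$.

Let $A$ be a complete Noetherian local domain of characteristic $p$ with finite residue field, and let $Q$ be a finite extension of its fraction field. We consider representations over $Q$ which come from continuous representations on finite $A$-modules, and we compute cohomology by localizing that of such a module. Local duality and the Euler characteristic formula hold in this setting [Ne, §5.2].

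Let $M'\subset M$ be representations such that $N_1$ acts trivially on $M'$ and on $M/M'$, and $N_2$ acts trivially on $M$. Let $Z^1(M,M')$ be the space of cocycles $c:\operatorname{Gal}_F/N_2\to M$ with $c(N_1)\subset M'$. It contains all coboundaries.

**6.1.2. Lemma.** *We have $\dim Z^1(M,M')=\dim M+n\dim M'$. The images of $Z^1(M,M')$ and $Z^1(M^*(1),M'^\perp)$ in $H^1$ are exact annihilators of each other.*

*Proof.* Put $\mathcal U=\mathcal O_{F^t}^\times/p$. By Kummer theory, $\operatorname{Hom}(N_1/N_2,\mu_p)=\mathcal U$, and $\operatorname{Hom}(N_1,\mu_p)/\mathcal U=\mathbb Z/p$.

The unit filtrations show that $\mathcal U$ is a colimit of finite iterated extensions of semilinear $\Gamma$-modules over $\bar k$. So $H^1(\Gamma,\mathcal U\otimes V)=0$ for every finite $\mathbb F_p[\Gamma]$-module $V$. Also $\operatorname{cd}_p\Gamma=1$. The Hochschild–Serre spectral sequence now gives two facts, which extend to tame representations over $Q$ by passing to the limit.

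- (a) Restriction $H^2(\operatorname{Gal}_F/N_2,V)\to H^2(N_1/N_2,V)$ is injective.
- (b) The sequence $0\to H^1(\operatorname{Gal}_F/N_2,V)\to H^1(\operatorname{Gal}_F,V)\to V(-1)^\Gamma\to0$ is exact.

The invariants and coinvariants of $\Gamma$ have the same dimension. So $\dim V(-1)^\Gamma=h^2(V)$ by duality, and (b) gives $\dim Z^1(\operatorname{Gal}_F/N_2,M')=(n+1)\dim M'$.

The space $Z^1(\Gamma,M/M')$ has dimension $\dim M/M'$. The obstruction to lifting one of its elements to $Z^1(M,M')$ vanishes on $N_1$, so it vanishes by (a). This proves the dimension formula.

The cup product of two cocycles as in the statement vanishes identically on $N_1\times N_1$. So it is zero by (a). The two images have dimensions $h^0(M)+n\dim M'$ and $h^2(M)+n\dim M/M'$. These add up to $h^1(M)$. ∎

### 6.2. The dimension bound

**6.2.1. Theorem.** *If $p$ is good for $G$, then $\dim\mathcal X_{\rm red}\le d$.*

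*Proof. Step 1: reductions.* The dimension is the growth exponent in $q$ of the number of $L$-homomorphisms to ${}^LG(\mathbb F_q)$, divided by $|\widehat G(\mathbb F_q)|$. Let $C$ be the centre of $\widehat G$. When we pass to $\widehat G/C$, each nonempty fibre has
$$|Z^1(\operatorname{Gal}_F,C(\mathbb F_q))|=|C(\mathbb F_q)|\cdot|H^2(\operatorname{Gal}_F,C(\mathbb F_q))|$$
elements. The last factor is bounded, by duality and because $L$ contains finitely many roots of unity. So we may assume that $\widehat G$ is adjoint.

Let $\mathcal Z$ be an irreducible component of $\mathcal X_{\rm red}$. The reduced stack for a general linear group is covered by finitely many families of successive extensions of unramified twists of fixed irreducible representations [EG, §5.5]. Wild inertia acts unipotently in these families.

Use a faithful representation of ${}^LG$ and generic flatness. At a general point $\bar\rho$ of $\mathcal Z$, we find a quotient domain $A$ of $R_{\bar\rho}/\varpi$, of dimension $\dim\mathcal Z+\dim\widehat G$, such that $\rho(N_1)$ is unipotent for the universal lift $\rho$ over $A$.

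*Step 2: an optimal filtration.* We use Kempf's method [Ke], giving $N_2$ weight two. Work over an algebraic closure of $\operatorname{Frac}A$. A point $\mu$ of the vector building of $\widehat G$ defines a parabolic subgroup $P$, subgroups $U_{\ge a}$ for $a>0$, and a filtration $\mathfrak g_{\ge a}$ of $\mathfrak g=\operatorname{Lie}\widehat G$. Consider the set of $\mu$ such that
$$\rho(N_1)\subset U_{\ge1},\qquad\rho(N_2)\subset U_{\ge2}.\tag{7}$$
This set is nonempty, since $\rho(N_1)$ lies in a Borel subgroup. It meets each apartment in a rational convex polyhedron, and only finitely many polyhedra occur up to conjugacy. So it has a unique point $\mu$ of least norm, for a rational norm invariant under ${}^LG$. By uniqueness, $\rho(\operatorname{Gal}_F)$ fixes $\mu$.

Let $Q$ be the field of definition of $P$ over $\operatorname{Frac}A$. Conjugate $\rho$ over $Q$ so that $P$ is standard, using a local section of $\widehat G\to\widehat G/P$. Let $\mathcal T$ be the space of cocycles $c:\operatorname{Gal}_F\to\mathfrak g_{\ge0}$ with $c(N_i)\subset\mathfrak g_{\ge i}$ for $i=1,2$.

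The derivations of $Q$ form a vector space of dimension $\dim A$. A derivation $D$ gives the cocycle $D(\rho)\rho^{-1}\in\mathcal T$. It is determined by this cocycle and by its effect on the point of $\widehat G/P$ that we used. Hence
$$\dim A\le\dim\mathcal T+\dim\widehat G/P.$$

There is an exact sequence
$$0\to Z^1(\operatorname{Gal}_F,\mathfrak g_{\ge2})\to\mathcal T\to Z^1(\mathfrak g_{\ge0}/\mathfrak g_{\ge2},\ \mathfrak g_{\ge1}/\mathfrak g_{\ge2})\to H^2(\operatorname{Gal}_F,\mathfrak g_{\ge2}).$$
Suppose that the last map is onto. Then Lemma 6.1.2 and the Euler characteristic formula give $\dim\mathcal T=\dim P+n\dim\mathfrak g_{\ge1}$. So $\dim\mathcal Z\le n\dim\mathfrak g_{\ge1}\le d$, as required.

*Step 3: the last map is onto.* If it is not, some nonzero $\psi\in H^0(\mathfrak g_{\ge2}^*(1))$ annihilates its image. Split the filtration by a rational cocharacter representing $\mu$. Let $j\geq2$ be maximal with $\psi|_{\mathfrak g_j}\neq0$, and view $\psi_j=\psi|_{\mathfrak g_j}$ as a homogeneous element of $\mathfrak g^*$.

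Put $M=\mathfrak g_{\ge j-2}/\mathfrak g_{\ge j}$ and $M'=\mathfrak g_{\ge j-1}/\mathfrak g_{\ge j}$. The space $Z^1(M,M')$ maps to the third term of the sequence. By the compatibility of connecting maps with duality, it is therefore orthogonal to the cocycle $\gamma\mapsto(\gamma-1)\psi_j$, which has values in $M^*(1)$. By Lemma 6.1.2, this cocycle lies in $Z^1(M^*(1),M'^\perp)$.

For $\gamma\in N_i$, let $X_{\gamma,i}\in\mathfrak g_i$ be the image of $\rho(\gamma)$ in $U_{\ge i}/U_{>i}$. The conclusion of the last paragraph says that
$$\operatorname{ad}^*(X_{\gamma,i})\,\psi_j=0\qquad(i=1,2).$$

Replace each factor $\mathrm{PGL}_m$ of $\widehat G$ by $\mathrm{GL}_m$. Since $p$ is good, the resulting Lie algebra has a nondegenerate invariant form. Under this form, $\psi_j$ becomes a nonzero nilpotent element $Y$ of $\mu$-weight $-j$, which commutes with all the $X_{\gamma,i}$.

Let $h$ be a cocharacter associated to $Y$ [Ja, §5]. It acts on $Y$ with weight $2$, and on the Lie algebra centralizer of $Y$ with weights at least $0$. It takes values in the derived group of the centralizer of a maximal torus $T_Y$ of the stabilizer of $Y$.

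The image of $h$ and $T_Y$ generate a maximal torus of the stabilizer of the line through $Y$. After conjugating $h$ and $T_Y$, we may assume that this torus contains $\mu$. Then $\mu+\frac j2h$ is a rational cocharacter of $T_Y$, so it is orthogonal to $h$. Hence $(\mu,h)<0$.

The $X_{\gamma,i}$ have $h$-weights at least $0$. So $\mu+\epsilon h$ still satisfies (7) for small $\epsilon>0$. It has smaller norm than $\mu$, which is a contradiction. ∎

When $\dim\mathcal X_{\rm red}\le d$, the group $\mathrm{CH}_d(\mathcal X_{\rm red})$ is the group of $d$-cycles. Such cycles can be pulled back to versal rings. This completes the proof of Theorem 2.

### 6.3. Crystalline lifts

**6.3.1. Corollary.** *Theorem 3 holds.*

*Proof.* Let $m(V(\lambda-\eta),\tau)\geq0$ be the Hilbert–Samuel multiplicity of $R^{\lambda,\tau}_{\bar\rho}/\varpi$. Extend it additively to all algebraic representations $V$ of $\mathbf G$. By Theorems 1 and 2, there is a class function $h$, independent of $V$ and $\tau$, with
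$$m(V,\tau)=\sum_{s\in\underline G(\mathbb F_p)\ \text{semisimple}}h(s)\operatorname{ch}V(s)\,\bar\sigma(\tau)(s).$$

By hypothesis, $m(V,\tau)>0$ for some $V$ and $\tau$. Put $U=1\oplus\operatorname{Lie}\mathbf G$. Let $a_i$ be the multiplicity of the trivial representation in $U^{\otimes2i}$. Integration over a compact form shows that $a_i^{1/2i}\to\dim U$. By positivity,
$$m(V\otimes U^{\otimes2i},\tau)\ge a_i\,m(V,\tau).$$
On the other hand, $|\operatorname{ch}U(s)|<\dim U$ for every noncentral $s$. So $h$ does not vanish on the central elements. Choose a character $\chi$ of the group of rational points of the centre of $\underline G$ such that $c=\sum_zh(z)\chi(z)\ne0$.

The weights $\lambda$ for which $\lambda-\eta$ restricts to $\chi$ form a coset of a subgroup of finite index. As $\lambda$ moves away from all the walls, $\operatorname{ch}V(\lambda-\eta)(s)/\dim V(\lambda-\eta)$ tends to $0$ for noncentral $s$, by Weyl's formula. Since $\bar\sigma(\tau_0)=1$, it follows that on this coset
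$$\frac{m(V(\lambda-\eta),\tau_0)}{\dim V(\lambda-\eta)}\longrightarrow c\neq0.$$
Hence $R_{\bar\rho}^{\lambda,\tau_0}\ne0$ for all $\lambda$ in the coset which are far enough from the walls. ∎
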